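\documentclass[10pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\Hom}{Hom}
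\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}

\begin{document}

\title[]{K3 surfaces and\\ linear spaces of matrices of constant rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a general K3 surface of genus $k(k+1)(n-1)$ gives a space of matrices of constant rank $kn$ which attains Westwick's upper bound. For $n,k\ge5$ we prove that this construction identifies the moduli space of such surfaces, birationally, with an irreducible component of the moduli space of these matrices, namely the one through the known $\SL_2$-equivariant example. This component is of general type. It follows that on every $\PP^n$ with $n\ge5$ infinitely many moduli spaces of stable bundles of rank $n-1$ have a component that is not unirational. We also explain Westwick's original matrices by means of norms and traces.
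\end{abstract}

\maketitle

\section*{Introduction}

An $(n+1)$-dimensional space of $a\times b$ matrices whose non-zero elements all have rank $r$ is the same thing as a matrix of linear forms on $\PP^n$ whose kernel and cokernel are vector bundles; see \cite{Syl,EH,IL}. Westwick \cite{Wes87} proved that $n\le a+b-2r$. When equality holds and $r<a\le b$, both bundles have rank less than $n$, and examples are accordingly rare. The known infinite series have $a=r+1$, in which case Chern classes force
\[
(a,b,r)=(kn+1,\ kn+n-1,\ kn)
\]
for some $k$. We call such matrices \emph{extremal}. Westwick \cite{Wes90} wrote down one for each $(n,k)$.

In \cite{BFL18}, Boralevi, Faenzi and Lella showed how to pass from a vector bundle to a matrix of constant rank. At the end of that paper they point out that Westwick's matrices lack a geometric explanation, and that further matrices with $b-r=n-1$ should be hard to find. In \cite{BFL22} they found a second series, which is $\SL_2$-equivariant and yields new stable bundles of rank $n-1$ on $\PP^n$. It is studied further in \cite{LM,BFF,RSWY}. Large families are known for $k=1$ (Tango bundles \cite{Tan}), for $n=2$, and for $(n,k)=(3,2)$, see \cite{MMR}. For $n\ge4$ and $k\ge2$ we know of no examples in the literature besides the two series, and of no description of their deformations. Both series are banded matrices, invariant under a torus.

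In this paper we show that the two series belong to large families, and we determine the whole irreducible component containing the equivariant one. The source of the new examples is a K3 surface carrying two rigid stable bundles $\cA$ and $\cB$ of ranks $k+1$ and $k$, with the same determinant. Stability forces every non-zero map $\cA\to\cB$ to have kernel $\OO$, so on global sections it has corank one (Theorem \ref{thmA}). Our main result, Theorem \ref{thmB}, says that for $n,k\ge5$ a general deformation of the equivariant matrix arises in this way, from a unique K3 surface.

As a consequence, no rational parametrization of all extremal matrices of these sizes can exist. The same holds for stable bundles of rank $n-1$ on $\PP^n$ (Theorem \ref{thmC}). To our knowledge these are the first non-unirational components of moduli spaces of bundles of rank less than $n$ on $\PP^n$ with $n\ge5$. They may be compared with the components formed by weighted Tango bundles \cite{Cas,Bah}.

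Let us say which ingredients were available. For $k=1$ the bundle $\cA$ is a Lazarsfeld--Mukai bundle. Its projective space of sections is central to Voisin's work on Green's conjecture \cite{Voi}, and its link with the Tango bundle was found by Rathmann \cite{Rat}. That two spherical classes give a Lagrangian $\PP^n$ in a moduli space of sheaves is well known \cite{BM,Bak}, and the slope argument of Lemma \ref{lem:kernel} is of a kind used by Yoshioka \cite{Yos}. What is new is the application to matrices of constant rank, the degeneration to the equivariant matrix, the Torelli theorem, and the computation of the tangent space. Our results concern the structure of the extremal spaces. They give no new triple $(a,b,r)$ for which Westwick's bound is attained, and we do not classify all components.

The main theorems are stated in \S\ref{main}. In \S\ref{construction} we construct the matrices and let them degenerate, and in \S\ref{torelli} we recover the surface from the matrix. The tangent space at the equivariant matrix is bounded in \S\ref{tangent}, and the proofs are completed in \S\ref{moduli}. In \S\ref{comparison} we attach an extremal matrix to each rational function of degree $k+1$, and find that Westwick's matrix comes from $z^{k+1}$.

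\section{Main results}\label{main}

\subsection{Notation and preliminaries}

We work over $\C$ and fix integers $n\ge3$ and $k\ge2$. Let $V,P,Q$ be vector spaces of dimensions $n+1$, $kn+1$, $kn+n-1$, and let $\PP^n$ be the space of lines in $V$.

\begin{defn}
A linear map $M:V\to\Hom(P,Q)$ is an \emph{extremal matrix} if $M(x)$ has rank $kn$ for all $x\ne0$. We denote by $\cX\subset V^*\otimes P^*\otimes Q$ the locally closed subscheme of extremal matrices, cut out by the minors of order $kn+1$. Two matrices are \emph{equivalent} if they lie in the same orbit of $G=\GL(V)\times\GL(P)\times\GL(Q)$.
\end{defn}

The transpose of $M\in\cX$ fits into an exact sequence
\begin{equation}\label{eq:seq}
0\to K_M\to Q^*\otimes\OO_{\PP^n}(-1)\to P^*\otimes\OO_{\PP^n}\to\OO_{\PP^n}(d)\to0,
\end{equation}
where $K_M$ is a bundle of rank $n-1$. The equation $c_n(K_M^*(-1))=0$ reads $\binom{kn+n}{n}=(d+1)\binom{kn+n-1}{n-1}$, so $d=k$. Thus $\ker M(x)$ is spanned by a vector $\gamma(x)$, where $\gamma\in\Sym^kV^*\otimes P$ is unique up to a scalar.

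Let $U_d$ be the space of polynomials in $z$ of degree at most $d$, with its usual action of $\SL_2$. The \emph{equivariant matrix} of \cite{BFL22} is
\[
M_0:U_n\to\Hom(U_{kn},U_{kn+n-2}),\qquad M_0(f)h=kf'h-fh'=-f^{k+1}(h/f^k)'.
\]
It is extremal, with $\gamma(f)=f^k$. The bundle $K_{M_0}$ is slope stable \cite[Theorem 2]{BFL22}.

We write $\cF_g$ for the moduli space of primitively polarized K3 surfaces $(S,L)$ with $L^2=2g-2$. It is irreducible of dimension $19$, and of general type for $g\ge63$ by \cite{GHS}. A bundle $\cA$ on $S$ is \emph{spherical} if $\End(\cA)=\C$ and $\Ext^1(\cA,\cA)=0$. Stability always means slope stability. A stable spherical bundle is determined by its rank and determinant, since these determine its Chern character and $\chi(\cA,\cA)=2>0$. From now on
\[
g=k(k+1)(n-1).
\]

\subsection{Main Theorems}

\begin{thm}\label{thmA}
A general $(S,L)\in\cF_g$ carries stable spherical bundles $\cA$ and $\cB$ of ranks $k+1$ and $k$, both with determinant $L$. The natural map
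\[
M_S:\Hom(\cA,\cB)\longrightarrow\Hom\big(\HH^0(\cA),\HH^0(\cB)\big)
\]
is an extremal matrix of size $(kn+1)\times(kn+n-1)$ in $n+1$ variables.
\end{thm}

For an irreducible $G$-variety $Y$, we denote by $Y/G$ a variety with function field $\C(Y)^G$. By Rosenlicht's theorem it parametrizes the general orbits.

\begin{thm}\label{thmB}
Assume $n\ge5$ and $k\ge5$. Then $\cX$ is smooth at $M_0$. If $\cX^0$ is the irreducible component containing $M_0$, then $S\mapsto M_S$ defines a birational map
\[
\cF_g\dashrightarrow\cX^0/G.
\]
In particular $\cX^0/G$ is a $19$-dimensional variety of general type.
\end{thm}

\begin{thm}\label{thmC}
Assume $n\ge5$ and $k\ge5$. The bundle $K_{M_0}$ lies on a unique irreducible component $\cN$ of the moduli space of stable bundles of rank $n-1$ on $\PP^n$. This component has dimension $n^2+2n+19$, and $\cN/\PGL_{n+1}$ is birational to $\cF_g$. In particular $\cN$ is not unirational.
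\end{thm}

\section{Construction of matrices from K3 surfaces}\label{construction}

We first build $\cA$ and $\cB$ on an elliptic surface. There the matrix itself degenerates, but its kernel $\gamma$ survives and is that of $M_0$.

\subsection{Bundles on an elliptic K3 surface}

Let $\epsilon:S_0\to\PP^1$ be an elliptic K3 surface with a section $\sigma$ and with all fibres integral. Denote the class of a fibre by $\phi$. The class $L_0=\sigma+g\phi$ is ample and primitive, with $L_0^2=2g-2$.

\begin{lem}\label{lem:elliptic}
There are spherical bundles $\cE_r$ of rank $r\ge1$ on $S_0$, with $\cE_1=\OO(\sigma)$, and exact sequences
\begin{equation}\label{eq:Er}
0\to\OO(2r\phi)\to\cE_{r+1}\xrightarrow{x_0}\cE_r\to0,
\end{equation}
such that $R\epsilon_*\cE_r=\OO_{\PP^1}(2r-2)$ and $R\epsilon_*\mathcal{H}om(\cE_{r+1},\cE_r)=\OO_{\PP^1}\cdot x_0$. The restriction of $\cE_r$ to a smooth fibre is stable of degree $1$.
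\end{lem}

\begin{proof}
Write $E_r$ for the restriction of $\cE_r$ to an arbitrary fibre. We construct $\cE_r$ by induction, so that $h^0(E_r)=1$, $h^1(E_r)=0$, $\End(E_r)=\C$ and $\epsilon_*\cE_r=\OO(2r-2)$. This holds for $r=1$.

Since $\omega_\epsilon=\OO(2\phi)$, relative duality gives $\epsilon_*\cE_r^*=0$ and $R^1\epsilon_*\cE_r^*=\OO(-2r)$. So there is an extension \eqref{eq:Er} which is non-split on every fibre. By Serre duality the connecting map $\HH^0(E_r)\to\HH^1(\OO)$ is an isomorphism. Hence $h^0(E_{r+1})=1$, $h^1(E_{r+1})=0$ and $\epsilon_*\cE_{r+1}=\OO(2r)$.

Next, $\Hom(E_r,\OO)=0$ and $\End(E_r)$ injects into $\Ext^1(E_r,\OO)$, so $\Hom(E_r,E_{r+1})=0$. By duality and Riemann--Roch, $\Ext^1(E_{r+1},E_r)=0$ and $\Hom(E_{r+1},E_r)=\C x_0$. As $\Hom(E_{r+1},\OO)=0$, we also get $\End(E_{r+1})=\C$. This completes the induction.

Finally $\epsilon_*\mathcal{E}nd(\cE_r)=\OO$ and $R^1\epsilon_*\mathcal{E}nd(\cE_r)=\OO(-2)$, so $\cE_r$ is spherical. A simple bundle of degree $1$ on a smooth elliptic curve is stable \cite{Ati}.
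\end{proof}

Set
\[
\cA_0=\cE_{k+1}\big(k(n-2)\phi\big),\qquad\cB_0=\cE_k\big((k(n-2)+n)\phi\big).
\]
From $c_1(\cE_r)=\sigma+r(r-1)\phi$ we see that both have determinant $L_0$. By the lemma,
\[
\HH^0(\cA_0)=U_{kn},\qquad\HH^0(\cB_0)=U_{kn+n-2},\qquad\Hom(\cA_0,\cB_0)=U_n\cdot x_0,
\]
and the corresponding higher cohomology groups vanish.

The only obstruction to deforming a simple bundle along with a K3 surface is the obstruction to deforming its determinant \cite{Muk}, \cite[\S4.5]{HL}. So there is a smooth irreducible $19$-dimensional variety $T$, with a point $0$, and a family $(S_\tau,L_\tau,\cA_\tau,\cB_\tau)_{\tau\in T}$ extending $(S_0,L_0,\cA_0,\cB_0)$, such that $T\to\cF_g$ is dominant. Shrink $T$ so that the bundles stay spherical and the above vanishings persist. Then choose trivializations
\[
\Hom(\cA_\tau,\cB_\tau)\simeq V,\qquad\HH^0(\cA_\tau)\simeq P,\qquad\HH^0(\cB_\tau)\simeq Q.
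\]

\subsection{Constant rank}

\begin{lem}\label{lem:kernel}
Let $\tau\in T$ be very general, so that $\operatorname{Pic}(S_\tau)=\mathbb Z L_\tau$. Then $\cA_\tau$ and $\cB_\tau$ are stable. Every non-zero map $x:\cA_\tau\to\cB_\tau$ has kernel $\OO_{S_\tau}$ and cokernel of finite length.
\end{lem}

\begin{proof}
Every component of the relative Quot scheme which meets the fibre over $\tau$ maps onto $T$. So a subsheaf of $\cA_\tau$ of rank $0<\rho\le k$ with $c_1=eL_\tau$ specializes to a subsheaf of $\cA_0$ of rank $\rho$ and degree $e$ on the fibres. Stability on a general fibre gives $e\le0$. Hence $\cA_\tau$ is stable, and likewise $\cB_\tau$.

Let now $\im x$ have rank $\rho\le k$ and $c_1=eL_\tau$. Stability gives
\[
\frac1{k+1}<\frac e\rho\le\frac1k,
\]
so $\rho=k$ and $e=1$. Thus $\coker x$ is a torsion sheaf with $c_1=0$, and $\ker x$ is reflexive of rank $1$ with $c_1=0$.
\end{proof}

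For every $\tau\in T$, the maximal minors of $x\in V$ define a section
\[
\gamma_\tau(x)=\wedge^kx\in\HH^0(\wedge^k\cA_\tau^*\otimes\det\cB_\tau)=\HH^0(\cA_\tau),\qquad\text{with } x\circ\gamma_\tau(x)=0.
\]

\begin{proof}[Proof of Theorem \ref{thmA}]
For very general $\tau$, Lemma \ref{lem:kernel} shows that each $x\ne0$ has a one-dimensional kernel on global sections. For all $\tau$ near such a point, the section $\gamma_\tau$ bounds the rank by $kn$. Stability and the opposite bound on the rank are open conditions.
\end{proof}

\subsection{The limit}

A \emph{linear syzygy} of $\gamma\in\Sym^kV^*\otimes P$ is an element of $V^*\otimes P^*$ which kills $x\otimes\gamma(x)$ for all $x$.

\begin{lem}\label{lem:syz}
The linear syzygies of $\gamma(f)=f^k$ are spanned by the $kn+n-1$ components of $M_0$, and these are independent.
\end{lem}

\begin{proof}
The components are independent because $U_{kn+n-2}$ is an irreducible representation. Identify $f\otimes f^k$ with the polynomial $f(a)f(b)^k$. These polynomials span the $n$-th power of the linear system spanned by $(a-t)(b-t)^k$, $t\in\C$. This system defines the map $\PP^1\times\PP^1\to\PP^{k+1}$ sending $(a,b)$ to the divisor $a+kb$. The map is injective since $k\ge2$, so its image is a non-degenerate surface of degree $2k$.

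A general section of codimension $2$ consists of $2k$ points in linearly general position in $\PP^{k-1}$. By Castelnuovo's lemma \cite{Har}, its Hilbert function is at least $1,k,2k-1,2k,2k,\dots$. Summing twice, the Hilbert function of the surface in degree $n$ is at least $kn^2+2$. So the space of syzygies has dimension at most $(n+1)(kn+1)-(kn^2+2)=kn+n-1$.
\end{proof}

\begin{prop}\label{prop:limit}
After shrinking $T$, there is a morphism $T\to\cX$, $\tau\mapsto M_\tau$, which sends $0$ to the equivariant matrix, and such that $M_\tau$ is equivalent to $M_{S_\tau}$ for general $\tau$.
\end{prop}

\begin{proof}
On $S_0$ we have $\wedge^k(fx_0)=f^k\cdot\wedge^kx_0$. Here $\wedge^kx_0$ is the inclusion $\OO(kn\phi)\to\cA_0$ of \eqref{eq:Er}, which induces $\HH^0(\cA_0)=U_{kn}$. So $\gamma_0(f)=f^k$ up to a scalar.

Let $Y_\tau$ be the space of linear syzygies of $\gamma_\tau$. For general $\tau$, the matrix $M_{S_\tau}$ defines a map $Q^*\to Y_\tau$. It is injective, as otherwise we could delete a component of $M_{S_\tau}$ and violate Westwick's bound. By Lemma \ref{lem:syz} and semicontinuity, the spaces $Y_\tau$ form a vector bundle of rank $kn+n-1$ near $0$. A suitable trivialization gives a family of matrices $M_\tau$ through the equivariant one, with $M_\tau(x)\gamma_\tau(x)=0$. These are extremal near $\tau=0$, again by semicontinuity of the rank.
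\end{proof}

\section{Recovering the surface from the matrix}\label{torelli}

In this section we assume $n\ge5$.

\subsection{A system of skew-symmetric forms}

Let $M\in\cX$ and $x\ne0$. Define
\[
\omega_x(u,v)=M(u)\,\partial_v\gamma(x)\ \in\ \coker M(x),\qquad u,v\in V.
\]
Differentiating $M(x)\gamma(x)=0$ once and twice shows that $\omega_x$ is a skew-symmetric form on $V/\C x$, the tangent space of $\PP^n$ at $x$. Each $\xi\in(\coker M(x))^*$ thus gives a scalar form $\xi\omega_x$. Consider the following open condition on $(M,x)$.
\begin{itemize}
\item[$(*)$] The map $\xi\mapsto\xi\omega_x$ is injective, and the subscheme of $\PP((\coker M(x))^*)\simeq\PP^{n-2}$ defined by $\xi\omega_x\wedge\xi\omega_x=0$ is finite of length at most $n$.
\end{itemize}

\begin{lem}\label{lem:star}
Condition $(*)$ holds for $M_0$ at a general $f\in U_n$.
\end{lem}

\begin{proof}
Let $z_1,\dots,z_n$ be the roots of $f$. The functionals $\xi_i(w)=\Res_{z_i}w/f^{k+1}$ span $(\coker M_0(f))^*$, with the single relation $\sum\xi_i=0$. Write $u/f=\alpha=\alpha_0+\sum\alpha_i/(z-z_i)$, and similarly $v/f=\beta$. Then $M_0(u)(kf^{k-1}v)/f^{k+1}=k(k\alpha'\beta-\alpha\beta')$, whence
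\[
\xi_i\omega_f(u,v)=k(k+1)\Res_{z_i}\alpha'\beta=k(k+1)\sum_{j\ne i}\frac{\alpha_i\beta_j-\alpha_j\beta_i}{(z_i-z_j)^2}.
\]
So, up to a constant, $\sum c_i\xi_i\omega_f$ has matrix $\big(c_{ij}/(z_i-z_j)^2\big)$, where $c_{ij}=c_i-c_j$. This proves injectivity.

The quadrics $c_{ij}c_{lm}$, with four distinct indices, define the reduced scheme $\{\xi_1,\dots,\xi_n\}$. We claim that they are combinations of the $4\times4$ Pfaffians of our matrix. It is enough to treat $n=5$. Put $m_5=c_{12}c_{34}$, and define $m_1,\dots,m_4$ by shifting indices cyclically. The identities
\[
c_{14}c_{23}=-m_1-m_4,\qquad c_{13}c_{24}=c_{12}c_{34}+c_{14}c_{23}
\]
and their shifts express all our quadrics, hence the five Pfaffians, in terms of the $m_i$. Take for the $z_i$ the vertices of a regular pentagon, in cyclic order, and let $\theta$ be the golden ratio. The Pfaffian with indices $1,2,3,4$ is then a non-zero multiple of
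\[
c_{12}c_{34}-\theta^{-4}c_{13}c_{24}+\theta^{-2}c_{14}c_{23}=(\theta^{-2}-\theta^{-4})\big((\theta^2+1)m_5-m_1-m_4\big).
\]
The other four are obtained by shifting. As $\theta^2+1>2$, the resulting circulant matrix is invertible. The claim follows for this choice of the $z_i$, hence for a general one.
\end{proof}

\subsection{A cover of degree $n$}

Let $\cU\subset T$ be the set of $\tau$ such that the conclusions of Lemma \ref{lem:kernel} and Proposition \ref{prop:limit} hold, $(*)$ holds for $M_\tau$ at a general point, the vectors $\gamma_\tau(x)$ span $P$, and the images of the $M_\tau(x)$ span $Q$. The last three conditions are open and hold at $\tau=0$. So $\cU$ contains the complement of a countable union of proper closed subsets.

Fix $\tau\in\cU$ and drop it from the notation. Let $\cZ\subset\PP^n\times S$ be the zero scheme of $\gamma$, with projections $\pi$ to $\PP^n$ and $p$ to $S$. By Lemma \ref{lem:kernel} the fibres $Z_x$ of $\pi$ are finite, and we have the Hilbert--Burch resolution
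\begin{equation}\label{eq:HB}
0\to\OO(-k-1)\boxtimes\cB^*\to\OO(-k)\boxtimes\cA^*\to\cI_{\cZ}\to0.
\end{equation}
Since $\chi(\cA^*)-\chi(\cB^*)=2-n$, the map $\pi$ is finite and flat of degree $n$. The bundles $\cA^*$ and $\cB^*$ have cohomology only in degree $2$, so pushing \eqref{eq:HB} forward gives
\begin{equation}\label{eq:tsch}
\pi_*\OO_{\cZ}/\OO_{\PP^n}\simeq R^1\pi_*\cI_{\cZ}\simeq K_M(-k).
\end{equation}
A fibre of $p$ is the locus where a $k\times(k+1)$ matrix of linear forms on $\PP^n$ drops rank, so it is non-empty. Hence the general fibre has dimension $n-2$, is arithmetically Cohen--Macaulay, and in particular is connected.

\begin{lem}\label{lem:cover}
The cycle map $\PP^n\to\Sym^nS$, $x\mapsto[Z_x]$, is finite. For general $x$, the scheme $Z_x$ consists of $n$ distinct points $t_1,\dots,t_n$. Let $e_i\in(\coker M(x))^*$ correspond under \eqref{eq:tsch} to the idempotent of $t_i$. Then the multiples of $e_1,\dots,e_n$ are the only $\xi$ for which $\xi\omega_x$ has rank $2$. Moreover $p$ is submersive at $(x,t_i)$, and $\ker dp=\ker(e_i\omega_x)$ there.
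\end{lem}

\begin{proof}
The cycle map is not constant because $p$ is surjective, so it is finite. Write the general cycle locally as $\sum_{i=1}^sm_it_i(x)$ with distinct $t_i$, and let $\eta$ be the symplectic form of $S$. By Mumford's theorem \cite{Mum}, the form $\sum m_it_i^*\eta$ comes from a regular $2$-form on $\PP^n$, so it vanishes. Thus $(t_1,\dots,t_s)$ parametrizes an $n$-dimensional isotropic subvariety of a symplectic manifold of dimension $2s$. Therefore $s=n$.

By local duality, $e_i$ is a non-zero multiple of the functional which evaluates a section of $\cB$ at $t_i$ and projects it to the line $\coker x(t_i)$. Choose frames in which $x(t_i)$ is the block matrix $\left(\begin{smallmatrix}1_{k-1}&0\\0&0\end{smallmatrix}\right)$. For $u\in V$, let $(\alpha(u),\beta(u))$ be the lower right $1\times2$ block of $u(t_i)$. Then $\partial_v\gamma(x)$ takes the value $\pm(0,\dots,0,\beta(v),-\alpha(v))$ at $t_i$. So $e_i\omega_x$ is a multiple of $\alpha\wedge\beta$, and it is non-zero by $(*)$. The differential of $p$, read on $\PP^n$ through the local isomorphism $\pi$, is $(\alpha,\beta)$ followed by an invertible matrix. This gives the last assertion.

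The only relation among the $e_i$ is $\sum e_i=0$. So they define $n$ distinct points, and by $(*)$ there are no others.
\end{proof}

\begin{prop}\label{prop:torelli}
Let $\tau,\tau'\in\cU$. Then $M_\tau$ and $M_{\tau'}$ are equivalent if and only if $S_\tau\simeq S_{\tau'}$. The stabilizer of $M_\tau$ in $G$ has dimension $2$.
\end{prop}

\begin{proof}
Isomorphic surfaces give equivalent matrices, by the uniqueness of $\cA$ and $\cB$. Conversely, use an equivalence to identify the two matrices, and let $\cZ$ and $\cZ'$ be the two covers of $\PP^n$. By Lemma \ref{lem:cover}, at a general point we can number the sheets so that $e_i'=\rho_ie_i$. This identifies the two covers over a dense open subset. Since $\sum e_i=\sum e_i'=0$, all the $\rho_i$ are equal to one rational function $\rho$ on $\PP^n$.

Let $s$ and $s'$ be local sections of $\pi_*\OO_{\cZ}$ and $\pi'_*\OO_{\cZ'}$ with the same image in $K_M(-k)$. Their values on the sheets satisfy
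\begin{equation}\label{eq:rho}
s_i-s_j=\rho\,(s'_i-s'_j).
\end{equation}
If $\rho$ were not constant, it would vanish on a divisor. At a general point $x$ of this divisor, \eqref{eq:rho} shows that no function separates the points of $Z_x$. So the cycle map would send a variety of dimension $n-1$ into the small diagonal, which is a surface. This contradicts its finiteness. Hence $\rho$ is constant, and \eqref{eq:rho} identifies the trace-free parts of $\pi_*\OO_{\cZ}$ and $\pi'_*\OO_{\cZ'}$. Thus $\cZ=\cZ'$.

By Lemma \ref{lem:cover}, the maps $p:\cZ\to S_\tau$ and $p':\cZ\to S_{\tau'}$ are submersions with $\ker dp=\ker dp'$ on a dense open subset. This subset meets every component of a general fibre of $p$, and that fibre is connected, so $p'$ contracts it to a point. By symmetry $p'=\iota\circ p$ for a birational map $\iota:S_\tau\dashrightarrow S_{\tau'}$. A birational map of K3 surfaces is an isomorphism.

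Apply this to an element of the stabilizer of $M_\tau$, acting on $\PP^n$ by $h$. We get an automorphism $\iota$ of $S_\tau$ with $[Z_{hx}]=\iota[Z_x]$ for all $x$. The group $\operatorname{Aut}(S_\tau)$ and the cycle map are finite, so there are finitely many such $h$. An element with $h=1$ acts on all the $\gamma(x)$ by one scalar. It is therefore scalar on $P$, and then on $Q$, by the definition of $\cU$. The triples of scalars fixing $M_\tau$ form a group of dimension $2$.
\end{proof}

\section{A closer look at the equivariant matrix}\label{tangent}

The goal of this section is the following estimate.

\begin{prop}\label{prop:tangent}
If $k\ge5$, the Zariski tangent space of $\cX$ at $M_0$ has dimension at most $\dim G+17$.
\end{prop}

\subsection{Reduction to semi-invariants}

Let $a,b$ be two variables, and define homogeneous polynomials $w_p\in\C[a,b]$ by
\[
W(s)=(1+sa)(1+sb)^k=\sum_{p\ge0}w_ps^p .
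\]
Thus $w_0=1$, $w_1=a+kb$, and $w_p=\binom kpb^p+\binom k{p-1}ab^{p-1}$. On $\C[X_1,X_2,\dots]$, where $X_p$ has weight $p$, consider the derivation given by $\cD X_p=(p-1)X_{p-1}$, so that $\cD X_1=0$. Let $\ev$ be the substitution $X_p\mapsto w_p$, and put
\[
\cR_d=\{\ev\Pi\ :\ \cD\Pi=0,\ \deg\Pi\le d\}\subset\C[a,b].
\]
Clearly $\cR_d\subset\cR_{d+1}$ and $\cR_d\cdot\cR_{d'}\subset\cR_{d+d'}$. The part $\cR_{d,j}$ of degree $j$ lies in the span of the monomials $a^ib^{j-i}$ with $i\le d$ and $j-i\le dk$. Let $\beta_{d,j}$ be the number of these monomials.

These spaces have a dual description. Let $\Lambda_d$ be the ring of symmetric polynomials in $s_1,\dots,s_d$. Let $X_{p_1}\cdots X_{p_r}$, for $r\le d$, act on $\Lambda_d$ by extracting the coefficient of $s_1^{p_1}\cdots s_r^{p_r}$. This identifies the polynomials of degree at most $d$ with the graded dual of $\Lambda_d$. The transpose of $\partial=\sum s_i^2\,\partial/\partial s_i$ is $\cD$, and $\Pi$ takes the value $\ev\Pi$ on $\prod_iW(s_i)$. If $f$ has roots $z_1,\dots,z_d$ and we set $s_i=1/(z-z_i)$, then $\partial=-d/dz$ and
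\begin{equation}\label{eq:gen}
\prod_iW(s_i)=\frac{f(z+a)f(z+b)^k}{f(z)^{k+1}}.
\end{equation}

\begin{lem}\label{lem:mult}
The tangent space of $\cX$ at $M_0$ is a sum of representations $U_{2j-2}$, $j\ge1$, with multiplicities $t_j\le\beta_{n,j}-\dim\cR_{n,j}$.
\end{lem}

\begin{proof}
A tangent vector is a linear map $\delta:U_n\to\Hom(U_{kn},U_{kn+n-2})$ with $\delta(f)f^k\in\im M_0(f)$ for all $f\ne0$. As $\HH^1(\OO_{\PP^n})=0$, we can write $\delta(f)f^k=M_0(f)\psi(f)$ with $\psi\in\Sym^kU_n^*\otimes U_{kn}$. This $\psi$ is unique up to multiples of $\gamma$.

Let $\delta$ be a highest weight vector. It commutes with translations in $z$, so it is a bidifferential operator with constant coefficients, homogeneous of some order $j\ge1$. It generates a copy of $U_{2j-2}$, since the operator $M_0$ of order $1$ is invariant. We can write $\delta(f)h=\mu\big(f(z+a)h(z+b)\big)$ for a unique functional $\mu$ on the span of our $\beta_{n,j}$ monomials.

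By complete reducibility, we may choose $\psi$ to commute with translations too. Then $\psi(f)/f^k$ is a polynomial in the $f^{(i)}/f$, hence an element of $\Lambda_n$. By \eqref{eq:gen},
\[
\mu\Big(\prod_iW(s_i)\Big)=\delta(f)f^k/f^{k+1}=\partial(\psi/f^k).
\]
Pairing with $\Pi\in\ker\cD$, we see that $\mu$ vanishes on $\cR_{n,j}$.
\end{proof}

\subsection{Some elements of $\cR_d$}

Put $\nabla=k\partial_a-\partial_b$. Then $\nabla W$ vanishes for $a=b$, and equals $s^2\partial_sW$ for $a=0$. The second fact says that $\nabla\ev\Pi\equiv\ev\cD\Pi$ modulo $a$. Hence
\begin{equation}\label{eq:nabla}
\nabla q\ \text{ vanishes on the lines $a=b$ and $a=0$, for all } q\in\cR_d.
\end{equation}
By the \emph{order} of a homogeneous polynomial we mean the exponent of the highest power of $a$ dividing it. By \eqref{eq:nabla}, no element of $\cR_{d,j}$ has order $1$.

\begin{lem}\label{lem:low}
Let $i\ge0$, $i\ne1$, and $\max(i,2)k\le e\le dk$. Then $\cR_{d,i+e}$ contains an element of order $i$.
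\end{lem}

\begin{proof}
Write $e=d'k+p$ with $0\le p<k$, so that $d'\ge\max(i,2)$. Let $f$ be monic of degree $d'$ with simple roots. We claim that $f^{(i)}/f^{k+1}$ has a non-zero residue. Otherwise it equals $(v/f^k)'$ for a polynomial $v$ of degree $1-i$. This is absurd if $i\ge2$. If $i=0$, the equation $v'f-kvf'=f$ forces $f$ to divide $v$, which is absurd too. Let $z_1$ be a root where the residue is non-zero.

Taking a residue is a functional on $\Lambda_d$ that kills $\partial\Lambda_d$. So the residues of \eqref{eq:gen}, and their homogeneous parts, lie in $\cR_d$. Apply this to $f$ if $p=0$, and to $(1+tz)f$ if $p>0$; in the latter case $d'+1\le d$. We obtain the element
\[
[t^p]\ \Res_{z=z_1}\ W\Big(\frac t{1+tz}\Big)\frac{f(z+a)f(z+b)^k}{f(z)^{k+1}}\ \in\ \cR_d .
\]
Its leading term in $b$ is $\binom kp\,b^e\Res_{z_1}f(z+a)/f(z)^{k+1}$. So its part of degree $i+e$ has order $i$.
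\end{proof}

\begin{lem}\label{lem:explicit}
Let $m$ be even, with $2\le m\le2k+2$, and put $\nu=2k+2-m$.
\begin{enumerate}[label=\roman*)]
\item The space $\cR_{2,m}$ contains $q_m=b^{m-2}\big(m(m-1)a^2+m\nu ab+k\nu b^2\big)$.
\item If $m\ge4$, then $\cR_{3,m+2}$ contains an element involving $a^3$.
\item If $m\ge6$, then $\cR_{3,m+3}$ contains an element not divisible by $w_1$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $m=2e+2$. The polynomial $\Pi=\sum_i(-1)^i\binom{2e}iX_{i+1}X_{2e-i+1}$ is killed by $\cD$. By Dixon's identity, the coefficient of $a^2b^{2e}$ in $\ev\Pi$ is
\[
\sum_i(-1)^i\binom{2e}i\binom ki\binom k{2e-i}=(-1)^e\frac{(k+e)!}{e!^2\,(k-e)!}\ne0.
\]
The two conditions \eqref{eq:nabla} determine the other two coefficients, and give i). Rescale $\Pi$ so that $\ev\Pi=q_m$.

Let $\cE$ be the derivation with $\cE X_p=(p+1)X_{p+1}$. Then $[\cD,\cE]$ is multiplication by twice the weight. Therefore $\cD$ kills the two cubics
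\begin{align*}
\Pi_1&=m\,\Pi\,\cE X_1-X_1\,\cE\Pi,\\
\Pi_2&=m(2m+1)\,\Pi\,\cE^2X_1-3(2m+1)\,\cE\Pi\,\cE X_1+3X_1\,\cE^2\Pi .
\end{align*}
From $\partial_sW=(w_1-a^2\partial_a-b^2\partial_b)W$ we get
\[
\ev\cE\Pi=(2w_1-a^2\partial_a-b^2\partial_b)q_m=\nu b^{m-1}\big(m^2a^2+(m(\nu-1)+2k)ab+k(\nu-2)b^2\big).
\]
Also $\ev\cE X_1=2kab+k(k-1)b^2$. So the coefficient of $a^3b^{m-1}$ in $\ev\Pi_1$ is
\[
2km^2(m-1)-m^2\nu=(2k+1)m^2(m-2),
\]
which proves ii).

At the point $(a,b)=(-k,1)$, the polynomials $X_1$, $\cE X_1$, $\cE^2X_1$, $\Pi$, $\cE\Pi$ evaluate to $k(k+1)$ times
\[
0,\qquad-1,\qquad-2(k-1),\qquad(m-1)(m-2),\qquad\nu m(m-2),
\]
respectively. Hence
\[
(\ev\Pi_2)(-k,1)=-k^2(k+1)^2(2k+1)(2m+1)\,m(m-2)(m-4),
\]
which proves iii).
\end{proof}

From now on we assume $k\ge5$.

\begin{lem}\label{lem:high}
Let $d\ge3$ and $0\le e<(d-1)k$, with $e\ne1$. Then $\cR_{d,d+e}$ contains an element involving $a^d$. For $d=3$ this holds for all $0\le e<3k$ with $e\ne1$.
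\end{lem}

\begin{proof}
Let $d=3$. For even $e\le2k$ take $w_1q_{e+2}$. For odd $e$ with $3\le e<2k$ use Lemma \ref{lem:explicit} ii). For $2k\le e<3k$, Lemma \ref{lem:low} gives an element of order $2$ in $\cR_{3,e+3}$. It involves $a^3$, because $\nabla(a^2b^{e+1})$ does not vanish for $a=b$.

For $d>3$, multiply these elements by $\lfloor(d-3)/2\rfloor$ of the $q_m$, and also by $w_1$ if $d$ is even.
\end{proof}

\subsection{The dimension count}

We write $[\,\cdot\,]$ for $1$ or $0$ according as the enclosed statement is true or false. Set
\[
\varepsilon_{d,j}=[j\le d+1]+[j\le dk+1]+[j\le dk+d-1],\qquad\lambda_{d,j}=\beta_{d,j}-\varepsilon_{d,j}.
\]
Note that $\varepsilon_{n,j}$ is the multiplicity of $U_{2j-2}$ in the Lie algebra of $G$.

\begin{lem}\label{lem:count}
For $d\ge3$ and $j\ge3$, we have $\dim\cR_{d,j}\ge\lambda_{d,j}-[j\in\{5,7\}]$.
\end{lem}

\begin{proof}
We may assume $j\le d(k+1)$, and we argue by induction on $d$. For $d=3$ the following table lists enough independent elements. Those described by their order come from Lemma \ref{lem:low}.
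\[
\begin{array}{l|c|l}
j&\lambda_{3,j}&\text{elements of }\cR_{3,j}\\\hline
3,\ 4&1&w_1^3,\text{ respectively }q_4\\
5,\ 7&2&w_1q_{j-1}\\
\text{even},\ 6\le j\le2k&2&q_j\text{ and Lemma \ref{lem:explicit} ii)}\\
\text{odd},\ 9\le j\le2k+1&2&w_1q_{j-1}\text{ and Lemma \ref{lem:explicit} iii)}\\
2k+2\le j\le3k&2&\text{orders }0\text{ and }2\\
3k+1,\ 3k+2&1&\text{order }2\\
3k+3&1&\text{order }3
\end{array}
\]

Let $d\ge4$ and $j\le(d-1)k$. Then $\lambda_{d,j}-\lambda_{d-1,j}=[j\ge d]-[j=d+1]$. When this equals $1$, Lemma \ref{lem:high} provides an element of $\cR_{d,j}$ outside $\cR_{d-1,j}$.

Let $d=4$ and $j\in\{3k+1,3k+2\}$, so that $\lambda_{4,j}=3$. Take an element of order $0$, an element of order $2$ in $\cR_{3,j}$, and $w_1$ times an element of order $2$ in $\cR_{3,j-1}$. The last one involves $a^4$, by the proof of Lemma \ref{lem:high}. So the three are independent.

Let $d=4$ and $3k+3\le j\le4k+3$. Lemma \ref{lem:low} gives elements of all orders $i\ne1$ with $\max(0,j-4k)\le i\le3$, and there are $\lambda_{4,j}$ such orders. For $j=4k+4$ it gives an element of order $4$.

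Finally let $d\ge5$ and $j>(d-1)k$. Put $u=j-dk$ and $j'=j-2k-2$. Since $k\ge5$, we have $j'\ge9$ and $j'\ge d$. Counting monomials gives
\[
\lambda_{d,j}-\lambda_{d-2,j'}=[u\le0]+[u\le3].
\]
As $q_{2k+2}$ is a multiple of $a^2b^{2k}$, the space $\cR_{d,j}$ contains $a^2b^{2k}\cR_{d-2,j'}$. This subspace has no element of order $0$ or $3$. By Lemma \ref{lem:low}, $\cR_{d,j}$ has an element of order $0$ if $u\le0$, and one of order $3$ if $u\le3$. This completes the induction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:tangent}]
Since $w_1,w_1^2\in\cR_n$, Lemma \ref{lem:mult} gives $t_1\le1=\varepsilon_{n,1}-2$ and $t_2\le2=\varepsilon_{n,2}-1$. For $j\ge3$, Lemma \ref{lem:count} gives $t_j\le\varepsilon_{n,j}+[j\in\{5,7\}]$. Therefore
\[
\sum_j(2j-1)t_j\le\dim G-2-3+9+13=\dim G+17.\qedhere
\]
\end{proof}

\begin{rem}
The exceptional orders $j=5,7$ contribute $U_8\oplus U_{12}$. This is the space of coefficients of the Weierstrass equation of an elliptic K3 surface, which agrees with the fact that $M_0$ was reached from $S_0$. The same representation appears in Shah's study of K3 surfaces of degree two \cite{Sha}.
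\end{rem}

\section{Moduli of matrices and of vector bundles}\label{moduli}

\begin{proof}[Proof of Theorem \ref{thmB}]
Consider the morphism $G\times T\to\cX$ which sends $(h,\tau)$ to $h\cdot M_\tau$, and let $\cX^0$ be the closure of its image. Since $T\to\cF_g$ is generically finite, Proposition \ref{prop:torelli} shows that the fibre through a very general point has dimension $2$ at that point. Thus
\[
\dim\cX^0=\dim G+19-2=\dim G+17 .
\]
By Proposition \ref{prop:limit} we have $M_0\in\cX^0$. By Proposition \ref{prop:tangent}, the scheme $\cX$ is smooth at $M_0$, and $\cX^0$ is the only component through this point.

The general orbit in $\cX^0$ has dimension $\dim G-2$. So $T\to\cF_g$ and $T\dashrightarrow\cX^0/G$ are both dominant and generically finite. By Proposition \ref{prop:torelli} they have the same very general fibres, hence they define the same subfield of $\C(T)$. Finally $g\ge120$, so $\cF_g$ is of general type.
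\end{proof}

To pass to vector bundles, we need that the matrix follows any deformation of its kernel.

\begin{lem}\label{lem:open}
Assume $n\ge4$ and let $M\in\cX$. The bundle $K_M$ determines $M$ up to $\GL(P)\times\GL(Q)$. In any family of bundles through $K_M$, the members near $K_M$ are of the form $K_{M'}$, with $M'\in\cX$ near $M$.
\end{lem}

\begin{proof}
From \eqref{eq:seq} we find that $\HH^1(K_M(-k))=\HH^3(K_M(-k))=0$. Moreover $\HH^2(K_M(-k))=\Ext^2(\OO(k),K_M)$ is one-dimensional, spanned by the class of \eqref{eq:seq}. So $K_M$ determines the complex $C=[Q^*\otimes\OO(-1)\to P^*\otimes\OO]$ in the derived category. The transpose of $M$ is recovered from it as its Beilinson complex.

In a family, the two vanishings imply that the extension class deforms. This gives a family of complexes $C'$, with cohomology sheaves $K'$ and $\OO(k)$. The groups $\mathbb H^i(C\otimes\Omega^j(j))$ vanish except for $(i,j)=(0,0)$ and $(0,1)$, where they equal $P^*$ and $Q^*$. By semicontinuity the same holds for nearby $C'$. So the Beilinson complexes of the $C'$ form a family of linear matrices of the same size, with cokernel $\OO(k)$ and kernel $K'$.
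\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Since $K_{M_0}$ is stable, $M\mapsto K_M$ maps a neighbourhood of $M_0$ in $\cX^0$ to the moduli space of stable bundles. By Lemma \ref{lem:open} and Theorem \ref{thmB}, the closure $\cN$ of its image is the only component through $K_{M_0}$. The lemma also shows that $\cN$ is birational to $\cX^0/(\GL(P)\times\GL(Q))$. Hence $\cN/\PGL(V)$ is birational to $\cF_g$. The general stabilizer in $\PGL(V)$ is finite by Proposition \ref{prop:torelli}, which gives the dimension. A variety that dominates a variety of general type of positive dimension is not unirational.
\end{proof}

\section{Comparison with Westwick's matrices}\label{comparison}

We end with a second construction, which contains both of the previously known series. Write $k+1=\ell m$, and let $\varphi:\PP^1\to\PP^1$ be a map of degree $\ell$. Identify $U_d$ with $\HH^0(\OO_{\PP^1}(d))$ and $U_{d-2}\,dz$ with $\HH^0(\omega_{\PP^1}(d))$. We then have the pull-back and the trace of differentials
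\[
\varphi^*:U_{nm}\to U_{n\ell m},\qquad\Tr_\varphi:U_{n\ell m-2}\to U_{nm-2}.
\]
For $f\in U_n$ and $h\in U_{kn}$, define
\[
M_{\varphi,m}(f)h=\Big(fh\bmod\varphi^*U_{nm},\ \Tr_\varphi\big((kf'h-fh')\,dz\big)\Big)\ \in\ \frac{U_{n\ell m}}{\varphi^*U_{nm}}\oplus U_{nm-2}.
\]
The target has dimension $n\ell m-1=kn+n-1$.

\begin{prop}\label{prop:westwick}
The matrix $M_{\varphi,m}$ is extremal. For $\ell=1$ it is $M_0$. For $m=1$ and $\varphi(z)=z^{k+1}$ it is Westwick's matrix $H_{n,k}$, as recalled in \cite[\S5]{BFL18}.
\end{prop}

\begin{proof}
Let $f\ne0$, and let $N\in U_n$ be its norm, so that $\operatorname{div}N=\varphi_*\operatorname{div}f$. Suppose that $h\ne0$ and $fh=\varphi^*H$. Then
\[
\Tr_\varphi\big((kf'h-fh')\,dz\big)=\Tr_\varphi\Big(\varphi^*H\cdot d\log\frac{f^{\ell m}}{\varphi^*H}\Big)=H\cdot d\log\frac{N^{\ell m}}{H^\ell}.
\]
This vanishes if and only if $H$ is proportional to $N^m$. Since $f$ divides $\varphi^*N$, the kernel of $M_{\varphi,m}(f)$ is the line spanned by $\varphi^*N^m/f$.

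Now take $m=1$ and $\varphi=z^{k+1}$. The first component consists of the coefficients $[z^j](fh)$ with $j\not\equiv0\pmod{k+1}$. Up to a constant, the second consists of the coefficients $[z^{i(k+1)}](ifh-zf'h)$ for $1\le i\le n-1$. With $f=\sum x_uz^u$, these are the columns of $H_{n,k}$.
\end{proof}

Thus the irregular columns in Westwick's matrix express that the trace of a logarithmic derivative is the logarithmic derivative of the norm. Letting $\varphi$ vary, we leave the K3 component.

\begin{prop}
The matrices $M_{\varphi,1}$ depend on at least $2k-n(n+2)$ moduli. If $n\ge5$ and $2k>n^2+2n+19$, the general one does not lie in $\cX^0$. In particular $\cX$ is then reducible.
\end{prop}

\begin{proof}
Attach to $M\in\cX$ the subspace $A_M\subset\Sym^kV^*$ spanned by the components of $\gamma$. For $M=M_{\varphi,1}$ it is spanned by the resultants $f\mapsto R(f,\kappa_z)$, where $\kappa_z\in U_k$ has divisor $\varphi^*\varphi(z)-z$. The Bezoutian of $\varphi$ is non-degenerate, so the $\kappa_z$ form a rational normal curve in $\PP(U_k)$.

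Writing $f$ in terms of its roots identifies $\Sym^kU_n^*$ with $\Sym^nU_k$, and $R(\cdot,\kappa)$ with $\kappa^n$. So $\dim A_M=kn+1$. As a rational normal curve is cut out by forms of degree $n$, we have $R(\cdot,\kappa)\in A_M$ only if $\kappa$ lies on this curve. Hence $A_M$ determines the curve, and therefore the fibres of $\varphi$, since $k\ge2$.

Pencils of degree $k+1$ depend on $2k$ parameters, so we get a $2k$-dimensional family of subspaces $A_M$. The group $\PGL(V)$ has dimension $n(n+2)$, which gives the first statement. By Theorem \ref{thmB}, the subspaces of dimension $kn+1$ coming from $\cX^0$ form a family of dimension at most $n^2+2n+19$. This gives the second.
\end{proof}

We do not know all the components of $\cX$, nor whether Theorem \ref{thmB} extends to $n=4$ or to $2\le k\le4$. For $n\ge5$ and these values of $k$, Proposition \ref{prop:torelli} still gives a family with $19$ moduli.

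\end{document}
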